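# The topology of a real plane curve in $\tilde O(d^{4+\varepsilon}(d+\tau))$ bit operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P\in\mathbb Z[X,Y]$ be square-free, of degree $d$, with $\tau$-bit coefficients. We compute the topology of the real curve $P=0$, with its cylindrical decomposition in the given coordinates, deterministically in $\tilde O(d^{4+\varepsilon}\tau+d^{5+\varepsilon})$ bit operations for every fixed $\varepsilon>0$. The best previous bound, with or without randomization, was $\tilde O(d^5\tau+d^6)$. The proof rests on faster deterministic algorithms for root isolation and for the gcd of univariate integer polynomials.

## 1. Results

An integer polynomial has *magnitude* $(n,\Lambda)$ if its degree is at most $n$ and its coefficients are at most $2^\Lambda$ in absolute value. All algorithms are deterministic, and costs are bit operations on a random access machine. The number $\varepsilon>0$ is arbitrary but fixed. The notation $\tilde O$ hides polylogarithmic factors. These factors and all implied constants may depend on $\varepsilon$.

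Let $P\in\mathbb Z[X,Y]$ be square-free of magnitude $(d,\tau)$. Write $P=p(X)Q(X,Y)$, where $p$ is the gcd of the coefficients of $P$ as a polynomial in $Y$. The *special values* are the real roots of $p\cdot\operatorname{Res}_Y(Q,\partial_YQ)$, or of $p$ if $Q$ is constant. Over each complementary interval, the curve is a disjoint union of graphs of continuous functions, called *branches*.

The *cylindrical description* of the curve lists the number of branches over each interval. For each special value $\alpha$, in increasing order, it also gives:

- whether the line $X=\alpha$ belongs to the curve;
- the ordered real roots of $Q(\alpha,Y)$, with multiplicities;
- for each of these roots, and for $\pm\infty$, the numbers of branches tending to it from the left and from the right.

An isotopic straight-line graph with $O(d^3)$ vertices and edges is read off directly from these data [5, §4.6].

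**Previous results.** Mehlhorn, Sagraloff and Wang [14] computed the topology in expected time $\tilde O(d^5\tau+d^6)$. Kobel and Sagraloff [13] made this bound deterministic. Both algorithms shear the curve. Diatta, Diatta, Rouillier, Roy and Sagraloff [5, Theorem 1] obtained the same bound for the cylindrical description in the original coordinates. To my knowledge, the bound has not been improved in any of these settings.

**Theorem 1.** *The cylindrical description of the real curve $P=0$ in the original coordinates, and an isotopic straight-line graph, can be computed in*
$$\tilde O\big(d^{4+\varepsilon}\tau+d^{5+\varepsilon}\big)$$
*bit operations.*

This saves a factor $d^{1-\varepsilon}$ for every $\tau$, with no genericity assumption. For $\tau\ge d$, the bound is within a factor $d^\varepsilon$ of the standard cost $\tilde O(d^4\tau)$ of computing the discriminant.

Two univariate tasks each cost $\tilde O(d^5\tau+d^6)$ in the earlier deterministic algorithms: isolating the roots of the discriminant, and computing gcds with it. We speed up both. Let $\operatorname{sep}(\alpha)$ denote the distance from a root $\alpha$ to the nearest other root, and let $\log^+x=\log_2\max(1,x)$.

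**Theorem 2.** *Let $f\in\mathbb Z[x]$ be square-free of magnitude $(n,\Lambda)$, with $\Lambda\ge n$.*

*(a) In $\tilde O(n^{1+\varepsilon}\Lambda)$ bit operations one can compute, for every complex root $\alpha$, a positive integer $K_\alpha$ and an approximation of $\alpha$ within $2^{-K_\alpha-4}$, where*
$$\operatorname{sep}(\alpha)\ge2^{-K_\alpha},\qquad K_\alpha=\tilde O\big(\Lambda+n\log^+|\alpha|+\log^+|1/f'(\alpha)|\big).$$

*(b) Afterwards, any $k$ roots can be approximated within $2^{-L}$ in $\tilde O(n^\varepsilon(n\Lambda+kL))$ bit operations.*

The previous worst-case bound for root isolation is Pan's $\tilde O(n^2\Lambda)$ [18], which was thought likely to be near-optimal [2]. Moroz [15] improves on it for well-conditioned inputs. Theorem 2(a) is almost linear in $n\Lambda$ for all inputs in its range.

**Theorem 3.** *Let $f,h\in\mathbb Z[x]$ be nonzero, of magnitudes $(m,\lambda)$ and $(n,\Lambda)$, where $\sqrt n\le m\le n$, $\lambda\ge m$ and $\Lambda\ge n$. Their primitive gcd can be computed in $\tilde O\big(n^{1/2+\varepsilon}(n\lambda+m\Lambda)\big)$ bit operations.*

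The previous deterministic bound is $\tilde O(n(n\lambda+m\Lambda))$ [4]; see also [8, Appendix A]. Quasi-linear gcd algorithms are known only with randomization.

## 2. Tools

We write $\|f\|$ for the sum of the moduli of the coefficients, and measure polynomial errors in this norm. The primitive square-free part of $f$ is $f^*$. The Mahler measure is multiplicative and satisfies $2^{-\deg f}\|f\|\le\operatorname{Mea}f\le\|f\|$. Hence an integer divisor of a polynomial of magnitude $(n,\Lambda)$ has magnitude $(n,O(n+\Lambda))$.

Call $G\in\mathbb C[x]$ *stable* if it is monic with all roots in the closed unit disc. If $G$ is stable and $\deg A,\deg G\le N$, expanding $1/G$ at infinity gives
$$\|A\operatorname{quo}G\|+\|A\operatorname{rem}G\|\le2^{O(N)}\|A\|.\tag{1}$$

We use four known results.

**(F1) Exact arithmetic** [7]. Integer and polynomial multiplication, exact division, reduction modulo many primes, Chinese remaindering and rational reconstruction take quasi-linear time. So do gcds, Padé approximation, multipoint evaluation and interpolation over $\mathbb F_p$, and Gauss reduction of a planar lattice [20].

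For $T\ge d$, a univariate gcd in magnitude $(d,T)$ costs $\tilde O(d^2T)$. If $Q\in\mathbb Z[X,Y]$ has degree at most $d$ in each variable and $T$-bit coefficients, all principal subresultant coefficients of $Q$ and $\partial_YQ$ can be computed in $\tilde O(d^4T)$ [7, §11.2].

**(F2) Approximate arithmetic** [12, 19]. Consider polynomials of degree at most $k$ and norm at most $2^L$, where $L\ge k$. The following can be computed within $2^{-L}$ at cost $\tilde O(kL)$:

- products, and quotients and remainders by a stable polynomial;
- values at $k$ points $w_i$ of the unit disc;
- $\prod_i(x-w_i)$ and $\sum_ic_i\prod_{j\ne i}(x-w_j)$, for $|c_i|\le2^L$.

**(F3) Approximate factorization** (Pan [18]; see [14, Theorem 2]). For $G$ stable of degree $k$ and $L\ge k\log k$, one can compute $w_1,\dots,w_k$ with $\|G-\prod(x-w_i)\|\le2^{-L}\|G\|$ at cost $\tilde O(kL)$.

**(F4) Isolation with multiple roots** [14]. Let $F\in\mathbb C[Y]$ be nonzero, of degree at most $d$, with leading coefficient $c$ and distinct roots $\beta_i$ of multiplicities $m_i$. Put
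$$\Gamma(F)=\sum_{i\ne j}m_im_j\log^+\frac1{|\beta_i-\beta_j|},\qquad H(F)=d\big(d+\log^+\|F\|+\log^+|1/c|\big)+\Gamma(F).$$
Given $\deg F$ and the number of distinct roots, one can compute all $m_i$, and each $\beta_i$ within $\operatorname{sep}(\beta_i)/64$. The cost is $\tilde O(dH(F))$, and the coefficients are needed to $\tilde O(H(F))$ bits.

This is a weakening of bound (2) in [14]. If there is only one distinct root, we set $\operatorname{sep}=1$ and read the root from the two top coefficients.

As in the earlier record bounds, (F3) and its consequence (F4) are used as black boxes. Feng and Nir [6] report that they could not verify parts of the published running-time analysis of (F3); we do not reprove it. Theorem 3 uses neither result.

Our amortized estimates all come from the following lemma, a variant of one in [5, §2].

**Lemma 4.** *Let $R\in\mathbb Z[x]$ be nonzero, with roots $\alpha$ of multiplicities $\mu_\alpha$. Assign to each root a polynomial $G_\alpha\in\mathbb Z[x]$ with $G_\alpha(\alpha)\ne0$, the same one to conjugate roots. If $R$ and all $G_\alpha$ have degree at most $n$ and norm at most $2^\Lambda$, then*
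$$\sum\mu_\alpha\log^+|\alpha|\le\Lambda,\qquad\sum\mu_\alpha\log^+|1/G_\alpha(\alpha)|\le2n\Lambda.$$

*Proof.* The first bound is $\operatorname{Mea}R\le\|R\|$. Let $A$ be an irreducible factor of $R$, and $G$ the polynomial assigned to its roots. Then
$$1\le|\operatorname{Res}(A,G)|\le(\operatorname{Mea}A)^n\,2^{\Lambda\deg A}\prod_{A(\alpha)=0}\min(1,|G(\alpha)|).$$
Multiply over all factors, with multiplicity. ∎

## 3. Evaluation at high precision

Horner's rule needs $\tilde O(nL)$ bit operations to evaluate a polynomial of degree $n$ to $L$ bits. When the coefficients are short, the modular composition method of Kedlaya and Umans [10] can be adapted to do much better.

**Lemma 5.** *Let $f\in\mathbb Z[x]$ have magnitude $(n,\Lambda)$, with $n\le\Lambda\le L$. Let $G$ be stable of degree $k\le2n$, given by its coefficients or its roots as dyadic numbers of $\tilde O(L)$ bits. Then $f\operatorname{rem}G$ can be computed within $2^{-L}$ at cost $\tilde O(n^\varepsilon(n\Lambda+kL))$. The same holds for the values of $f$ at $k$ such points of the unit disc.*

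*Proof.* The last assertion follows from the first and (F2).

*Reduction to an exact problem.* Fix an integer $m\ge6/\varepsilon$ and put $b=\lceil(n+1)^{1/m}\rceil$. Write
$$f(x)=F(x,x^b,\dots,x^{b^{m-1}}),$$
where $F$ has the same coefficients as $f$ and partial degrees less than $b$. The polynomials $a_j=x^{b^j}\operatorname{rem}G$ have norm $2^{O(n)}$, and
$$f\operatorname{rem}G=F(a_0,\dots,a_{m-1})\operatorname{rem}G.$$
By (1), it suffices to replace each $a_j$ by a rounded value $2^{-\nu}A_j$, with $A_j\in\mathbb Z[\mathrm i][x]$ and $\nu=O(bL)$. Computing the $A_j$ by repeated squaring, and taking the final remainder, costs $\tilde O(b^2kL)$ by (F2).

Let $\Phi$ be the homogenization of $F$ to degree $m(b-1)$. It remains to compute $\Phi(A_0,\dots,A_{m-1},2^\nu)$ exactly.

Write the integers in these arguments in base $t=2^\Lambda$, and treat $t$ and $\mathrm i$ as indeterminates. The result then has degrees $O(bk)$, $O(b^2L/\Lambda)$ and $O(b)$ in $x$, $t$ and $\mathrm i$. Its coefficients have $\tilde O(b\Lambda)$ bits. Kronecker substitution turns it into a univariate polynomial of degree less than some $N=O(b^4kL/\Lambda)$.

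We compute this polynomial modulo $\tilde O(b\Lambda)$ consecutive primes $p>N$, by evaluation and interpolation. For each $p$, the only task not covered by (F1) is to evaluate $\Phi$ at $N$ points of $\mathbb F_p^{m+1}$.

*Evaluation by tables.* Lift the points and coefficients to $\{0,\dots,p-1\}$. The resulting integer values have $O(b\log p)$ bits, so they are determined by their residues modulo the primes $q$ up to some bound $\tilde O(b)$.

For each such $q$, tabulate the lifted polynomial on all of $\mathbb F_q^{m+1}$, applying Horner's rule to one variable at a time. This costs $\tilde O(b^{m+2})$. Then look up the $N$ values. Including Chinese remaindering, the cost for one $p$ is $\tilde O(b^{m+3}+bN)$.

Since $b^m=O(n)$, the total is $\tilde O(b^4n\Lambda+b^6kL)$. Finally, $b^6=O(n^\varepsilon)$. ∎

For a point $|w|>1$, apply the lemma to the reversed polynomial at $1/w$. This adds $O(n\log|w|)$ to $L$.

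## 4. Root isolation: proof of Theorem 2

At precision $K$, only $O(n\Lambda/K)$ roots are still unresolved. We carry only the factor containing them to the next precision. Lemma 5 allows us to do so without handling $n$ long numbers.

### 4.1 Normalization

Assume $\deg f=n\ge2$. We first move the roots into a disc; [6] has a similar step.

Let $\mu=\max_{[-1,1]}|f|$. Round the points $\cos(j\pi/8n)$, $0\le j\le8n$, to dyadic points of $[-1,1]$, with error at most $1/(4n^2)$. Let $c$ be a rounded point at which $|f|$ is largest. The inequalities of Bernstein and Markov give $|f(c)|\ge\mu/2$ and $|f^{(k)}(c)|\le n^{2k}\mu$. Since $e^{1/4}-1<1/2$, Taylor's formula shows that no root lies within $1/(4n^2)$ of $c$.

Let $\rho$ be the largest power of two not exceeding $1/(8n^2)$. Let $f_1$ be $x^nf(c+\rho/x)$ with denominators cleared. It has $\tilde O(\Lambda)$-bit coefficients and costs $\tilde O(n\Lambda)$ to compute. Its roots $z=\rho/(\alpha-c)$ satisfy
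$$2^{-O(\Lambda)}\le|z|\le\tfrac12,\qquad\operatorname{sep}(\alpha)\ge\rho\operatorname{sep}(z),\qquad|f_1'(z)|\ge\rho|z|^{n}|f'(\alpha)|.$$
Converting $z$ to $\alpha$ loses $O(\Lambda)$ bits of precision. So the theorem for $f_1$ implies the theorem for $f$.

From now on, the roots of $f$ lie in $|z|\le1/2$, $\|f\|\le2^\Lambda$, and $\Lambda\ge n\log n$.

### 4.2 The invariant

For a set $S$ of roots, define
$$g_S=\prod_{z\in S}(x-z),\qquad u_S=\sum_{z\in S}\frac{g_S}{f'(z)(x-z)}.$$
We run stages $K=\Lambda,2\Lambda,4\Lambda,\dots$. Let $c_1$ be a large constant and $c_2$ a much larger one. Stage $K$ begins with a set $S$ of unresolved roots such that:

1. every root $z\notin S$ has $|f'(z)|\ge2^{-K}$;
2. $|S|=O(n\Lambda/K)$;
3. $g_S$ and $u_S$ are known within $2^{-c_1K}$.

Initially $S$ contains all roots, $g_S=f/\operatorname{lc}f$ and $u_S=1/\operatorname{lc}f$.

Write $g=g_S$, $u=u_S$, $h=f/g$ and $t=(\operatorname{lc}f)\,u_{S^c}$. The partial fraction expansion of $1/f$ gives
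$$uh+tg=1.$$
By condition 1, $\|t\|\le2^{O(K)}$. Dividing $1-tg$ by $h$ and using (1) gives $\|u\|\le2^{O(K)}$. The same bound holds for $g$ and $h$.

### 4.3 One stage

**Lifting.** We use Newton's iteration for a factor, as in [12, 19]. Let $G=g+\Delta$ and $U=u+\Theta$ be the current approximations. Here $\Delta$ and $\Theta$ have degree less than $|S|$ and norm at most $\xi\le2^{-c_1K}$. Set
$$G_1=G+(Uf\operatorname{rem}G),\qquad h_1=f\operatorname{quo}G_1,\qquad U_1=U(2-Uh_1)\operatorname{rem}G_1.$$
By Rouché's theorem, every monic polynomial of degree $|S|$ at distance less than $2^{-n}$ from $g$ is stable. From $uh+tg=1$ we obtain
$$G_1-g=-(t\Delta^2+\Theta h\Delta)\operatorname{rem}G,$$
$$U_1-u=\big((U+\Theta)t(g-G_1)-\Theta^2h+U^2(h-h_1)\big)\operatorname{rem}G_1,$$
and $h_1-h=((g-G_1)h)\operatorname{quo}G_1$. By (1), both new errors are at most $2^{O(K)}\xi^2\le\xi^{3/2}$. This remains true if $G_1$ and $U_1$ are rounded within $\xi^2$.

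The polynomial $f$ enters only through $f\operatorname{rem}G$ and
$$h_1\operatorname{rem}G_1=(f\operatorname{rem}G_1^2)\operatorname{quo}G_1.$$
Lemma 5 computes these. After $O(1)$ iterations, we know $g$ and $u$ within $\delta/2$, where $\delta=2^{-c_2K}$.

**Selecting roots.** By (F3), compute $\hat g=\prod(x-w_i)$ with $\|\hat g-g\|\le\delta$. Rouché's theorem gives $|w_i|<3/4$. Compute each $f'(w_i)$ within $\delta$ by Lemma 5. *Accept* $i$ if the computed modulus is at least $2^{-K-1}$.

Choose $E=2^{O(K)}$, independent of $c_2$, that bounds $|f''|,|g''|,|\hat g''|,|h'|$ and $2^{K+3}|h|$ on the unit disc. We use the following fact.

> **(∗)** Let $\phi\in\{f,g,\hat g\}$. Suppose $|w|\le3/4$, $|\phi(w)|\le\delta$ and $|\phi'(w)|\ge1/E$. Then $\phi$ has exactly one root in $|x-w|<E^{-2}$, counted with multiplicity. That root is within $2E\delta$ of $w$.

Indeed, on a circle $|x-w|=r$ with $2E\delta<r\le E^{-2}$, we have
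$$|\phi(x)-\phi'(w)(x-w)|\le\delta+Er^2/2<r/E,$$
and Rouché's theorem applies.

If $i$ is accepted, then $|g(w_i)|\le\delta$, and $f'=g'h+gh'$ gives $|g'(w_i)|\ge1/E$. By (∗), there is a unique $z_i\in S$ within $2E\delta$ of $w_i$. It satisfies $|f'(z_i)|\ge2^{-K-2}$.

Conversely, let $z\in S$ have $|f'(z)|\ge2^{-K-2}$. Then $|g'(z)|\ge2/E$, so (∗) applies to $\hat g$ at $z$. Exactly one index $i$ therefore has $|w_i-z|\le2E\delta$. If $|f'(z)|\ge2^{-K}$, this index is accepted.

Thus the $z_i$ are distinct, and their set $C$ contains every $z\in S$ with $|f'(z)|\ge2^{-K}$. Applying (∗) to $f$ gives $\operatorname{sep}(z_i)\ge E^{-2}$. We output $w_i$ and $K_{z_i}=\lceil2\log E\rceil$.

**Deflation.** Put $S'=S\setminus C$. Then
$$g_{S'}=g_S/g_C,\qquad u_{S'}=(u_S-u_Cg_{S'})/g_C.$$
We know each $z_i$ and $1/f'(z_i)$ within $2^{O(K)}\delta$. By (1) and (F2), these formulas give $g_{S'}$ and $u_{S'}$ within $2^{O(K)}\delta\le2^{-2c_1K}$.

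Every $z\in S'$ has $|f'(z)|<2^{-K}$, so $|S'|=O(n\Lambda/K)$ by Lemma 4. All three conditions now hold for stage $2K$.

### 4.4 Cost and refinement

A stage costs $\tilde O(n^\varepsilon(n\Lambda+|S|K))=\tilde O(n^{1+\varepsilon}\Lambda)$. By condition 2, $S$ is empty after $O(\log n)$ stages. A root $z$ is output no later than the first stage with $K\ge\log|1/f'(z)|$. This proves (a).

For (b), roots already known accurately enough need no work. Every other requested root was output at a stage $K=O(L)$, with error at most $2E\delta\le E^{-4}$. From there, a scalar Newton step takes an error $\xi$ to at most $E^2\xi^2$. So $O(\log L)$ steps at working precision $O(L)$ suffice. Lemma 5 evaluates $f$ and $f'$ for all these roots at once. ∎

## 5. A lattice lemma

We use the recursive reduction scheme of Neumaier and Stehlé [16], whose bound is $O(J^{4+\varepsilon}B^{1+\varepsilon})$. For $B\ge J$, working at precision $O(B)$ saves a factor $J$. Precision control of this kind appears, with a heuristic analysis, in [11]. We prove the version that we need.

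**Lemma 6.** *Let $J\ge2$ be a power of two and $B\ge J$. Let $\mathcal L$ be spanned by the columns of a nonsingular upper triangular integer $J\times J$ matrix with entries bounded by $2^B$. A nonzero vector of $\mathcal L$ of length at most $2^{O(J)}(\det\mathcal L)^{1/J}$ can be found at cost $\tilde O(J^{3+\varepsilon}B)$.*

*Proof.* Let $\ell_i$ be the logarithm of the length of the $i$-th Gram–Schmidt vector of the current basis. Initially $0\le\ell_i\le B$.

**The schedule.** Fix a power of two $k_0\ge4$ of order $J^{\varepsilon/3}$. For an interval $I$ of $m$ indices, with $m$ a power of two, define Reduce$(I)$ as follows.

- If $m=2$, Gauss-reduce the two vectors, projected orthogonally to the basis vectors preceding $I$.
- Otherwise, split $I$ into $k=\min(m,k_0)$ blocks of length $b=m/k$. Make $\lceil k^2\log(2JB)\rceil$ tours. A tour calls Reduce on the union of blocks $i$ and $i+1$, for $i=1,\dots,k-1$.

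The recursion has bounded depth. At each level the size is divided by $k/2$, and the number of calls is multiplied by $\tilde O(k^3)$. So there are $\tilde O((J/m)^3)$ calls of size $m$.

Gauss reduction preserves $\ell_i+\ell_{i+1}$. Both new values lie between the old ones, and the new $\ell_i$ is at most their mean plus $\frac14\log\frac43$. Our implementation will satisfy these inequalities up to $O(\delta)$, where $\delta=2^{-cB}$ for a large constant $c$. There are only $\tilde O(J^3)$ reductions, so $-1\le\ell_i\le B+1$ throughout.

**Quality.** Let $\Sigma_j$ be the sum of the first $j$ values $\ell_i$ in $I$. We claim that after Reduce$(I)$,
$$\Sigma_{m/2}\le\tfrac12\Sigma_m+\gamma(m/2)^2,\tag{2}$$
where $\gamma=O(1)$ is the number of recursion levels of this call. For $m=2$ this holds with $\gamma=1$.

For the induction step, put
$$e_i=\Sigma_{ib}-\tfrac ik\Sigma_m-(\gamma-1)b^2\,i(k-i),\qquad 0\le i\le k.$$
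Then $e_0=e_k=0$. The $i$-th subcall changes only $e_i$, and by induction leaves $e_i\le(e_{i-1}+e_{i+1})/2$.

Suppose $e_i\le\theta\,i(k-i)$ for all $i$, with $\theta\ge0$. The $i$-th subcall then gives $e_i\le\theta(i(k-i)-1)$. A tour therefore replaces $\theta$ by $(1-4/k^2)\theta$. We may start with $\theta=2JB$, so we end with $\theta\le1$. Taking $i=k/2$ proves (2).

Now apply Reduce successively to the first $J,J/2,\dots,2$ indices. By (2), the final basis has $\ell_1\le\frac1J\log\det\mathcal L+O(J)$, as required.

**Implementation.** Call an upper triangular matrix $A$ *size-reduced* if $|A_{ij}|\le|A_{ii}|$ for $j>i$. A call at depth $t$ receives a size-reduced dyadic matrix $A$ with $O(B)$-bit entries. For every real vector $x$, the length $\|Ax\|_2$ agrees, within a factor $2^{t\delta}$, with the length of the corresponding combination of projected basis vectors.

Such agreement survives changes of basis. It also passes to projected subblocks, because projection amounts to minimizing over the earlier coordinates. In particular, Gauss reduction of $A$ for $m=2$ has the accuracy assumed above.

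A call keeps $A$ fixed and accumulates a unimodular matrix $U$, which it finally returns. After each subcall it does three things:

1. It updates $U$ by the subcall's transformation.
2. It computes a triangular $R$ such that $\|Rx\|_2$ and $\|AUx\|_2$ agree within a factor $2^\delta$ for all $x$.
3. It size-reduces $R$ exactly, updating $U$. This does not change the $\ell_i$.

The next subcall receives a diagonal block of $R$. The outermost sequence of calls is handled in the same way, with $A$ the size-reduced input basis.

The diagonal entries of $A$ and $R$ have moduli between $1/4$ and $2^{B+2}$. Since $m\le B$, a size-reduced matrix with such a diagonal has norm and inverse norm $2^{O(B)}$. Hence $U$ and $U^{-1}$ have norm $2^{O(B)}$ after every size reduction, with a constant independent of the number of tours.

In step 2, $AU$ therefore has condition number $2^{O(B)}$. By backward stability [9, Ch. 19], Householder QR with $O(B)$ bits provides $R$. In step 3, we reduce each column against the already reduced ones. The largest ratio $|R_{ij}/R_{ii}|$ in that column grows at most from $u$ to $2u+1$ per operation, so all numbers keep $O(B)$ bits.

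The work after each subcall is thus $\tilde O(m^3B)$. Summing over all calls gives $\tilde O(k_0^3J^3B)$. ∎

## 6. Deterministic gcd: proof of Theorem 3

Remove powers of $x$, so that $f(0)\ne0$. Let $g$ be the primitive gcd, and put $a=f/g$, $b=h/g$ and $W=n\lambda+m\Lambda$. Then
$$\log\|a\|=O(\lambda),\qquad1\le|\operatorname{Res}(a,b)|\le2^{O(W)}.$$
Let $r$ be the power of two with $\sqrt n\le r<2\sqrt n$. We will use
$$r\le2\lambda,\qquad\lambda+\Lambda=O(W/r),\qquad n\Lambda+nW/r+r^3\lambda=O(rW).$$

We cannot afford to find a prime that preserves the degree of the gcd. Instead we use primes that nearly preserve it. They determine $a/s$ for an unknown polynomial $s$ of degree less than $2r$. We then find $s$ at a cost of only $\tilde O(r)$ per prime.

**Step 1: primes with small defect.** Such primes are also used by Nir [17] for finding integer roots. For $p\nmid f(0)\operatorname{lc}(f)\operatorname{lc}(h)$, compute $v_p=f/\gcd(f,h)$ in $\mathbb F_p[x]$, scaled so that $v_p(0)=1$. Then
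$$a\equiv v_pe_p\pmod p,$$
where $e_p$ is a gcd of $a$ and $b$ modulo $p$.

The Sylvester matrix of $a,b$ has corank $\deg e_p$ modulo $p$, so $p^{\deg e_p}$ divides $\operatorname{Res}(a,b)$. Hence only $O(W/r)$ primes have $\deg e_p>r$.

Process the first $2K$ admissible primes, for a sufficiently large $K=\tilde O(W/r)$. Retain the $K$ primes with the largest $\deg v_p$. All retained primes have $\deg e_p\le r$. The cost is $\tilde O(n(\lambda+\Lambda+K))=\tilde O(rW)$.

**Step 2: one short vector.** Let $M$ be a product of retained primes such that $\log M$ is about a large constant times $\lambda$. Compute $w\in\mathbb Z[x]$ with $w(0)=1$ and $wv_p\equiv1\pmod{(p,x^{4r})}$ for all $p\mid M$.

Consider the lattice with basis
$$x^iw\bmod x^{4r}\quad(0\le i<r),\qquad Mx^i\quad(r\le i<4r).$$
Ordered by decreasing $i$, this basis is upper triangular, with determinant $M^{3r}$. At cost $\tilde O(r^{3+\varepsilon}\lambda)$, Lemma 6 finds a nonzero element $y$ with $\|y\|\le2^{O(r)}M^{3/4}$. By the choice of $M$, we have $\|y\|\,\|a\|<M$.

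Modulo $(p,x^{4r})$, for $p\mid M$, the product $yv_p$ has degree less than $r$. So $ya$ has degree less than $2r$ there. The coefficients of $ya$ in degrees $2r,\dots,4r-1$ are therefore divisible by $M$. They are smaller than $M$, so they vanish. Thus, over $\mathbb Z$,
$$ya\equiv s\pmod{x^{4r}},\qquad\deg s<2r,\qquad\log\|s\|=O(\lambda).\tag{3}$$
Since $a(0)\ne0$ and $y\ne0$, we have $s\ne0$.

**Step 3: values of $a/s$ and $b/s$.** For *every* retained prime, (3) gives
$$yv_p\equiv s/e_p\pmod{(p,x^{4r})}.$$
Since $\deg s<2r$ and $\deg e_p\le r$, Padé approximation recovers $s/e_p\in\mathbb F_p(x)$. Dividing by $v_p$ gives $s/a$ modulo $p$.

Evaluate these functions at the first $O(n)$ positive integers $i$. If $f(i)\ne0$, the rational number $s(i)/a(i)$ has $\tilde O(\lambda)$ bits, and only $\tilde O(\lambda)$ primes divide $f(i)$. Rational reconstruction from the other retained primes gives this number exactly.

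Choose a set $I\subset\{1,\dots,N\}$, with $N=O(n)$ and $|I|=n+4r+1$, on which $fs$ does not vanish. For $i\in I$, we now know in lowest terms
$$\frac{a(i)}{s(i)}\qquad\text{and}\qquad\frac{b(i)}{s(i)}=\frac{h(i)}{f(i)}\cdot\frac{a(i)}{s(i)}.$$
This step costs $\tilde O(rW)$.

**Step 4: removing the large degree.** We compute syndromes, as in Reed–Solomon decoding. Let $Z=\prod_{i\in I}(x-i)$. For $c\in\{a,b\}$, partial fractions give
$$\frac c{sZ}=\frac{t_c}s+\sum_{i\in I}\frac{c(i)/s(i)}{Z'(i)(x-i)},\qquad\deg t_c<\deg s,\qquad t_cZ\equiv c\pmod s.\tag{4}$$
The left side is $O(x^{-4r-1})$ at infinity. So the coefficients of $x^{-1},\dots,x^{-4r}$ in $t_c/s$ are the first $4r$ coefficients of the power series
$$-\frac1{N!}\sum_{i\in I}\frac{\gamma_i}{1-iz},\qquad\gamma_i=\frac{N!}{Z'(i)}\cdot\frac{c(i)}{s(i)}.$$
Because $Z'(i)$ divides $N!$, each $\gamma_i$ has a numerator of $\tilde O(\lambda+\Lambda)$ bits and a denominator of $\tilde O(\lambda)$ bits.

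Add these fractions in a balanced binary tree, keeping numerators and denominators in $\mathbb Z[z]/(z^{4r})$. A node with $j$ leaves holds $O(\min(j,r))$ integers of $\tilde O(\Lambda+j\lambda)$ bits. Each level therefore costs $\tilde O(n\Lambda+rn\lambda)=\tilde O(rW)$. The result consists of $O(r)$ integers of $\tilde O(W)$ bits.

**Step 5: recovering $s$ and $a$.** Consider the unknown nonzero integer
$$E=N!\,\operatorname{lc}(fhs)\operatorname{Res}(a,b)\prod_{i\in I}s(i).$$
It has $\tilde O(W)$ bits.

If $p\nmid E$, then (4) reduces modulo $p$, and $Z$ is invertible modulo $(p,s)$. The reduced denominator of $t_c/s$ over $\mathbb F_p$ is therefore $s/\gcd(s,c)$. Padé approximation finds it from the $4r$ known coefficients. Since $a$ and $b$ are coprime modulo $p$, the monic lcm of the two denominators is $s/\operatorname{lc}s$.

Run this computation for the first $\tilde O(W)$ primes, whose product we call $\Pi$. Record $0$ whenever it fails. The total cost is $\tilde O(rW)$.

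The primes dividing $E$ may give wrong answers, which we handle as in [3]. Let $s_j$ be the $j$-th coefficient of $s$, and let $\sigma_j$ be the Chinese remainder of the recorded $j$-th coefficients. The lattice
$$\{(u,v)\in\mathbb Z^2:u\equiv\sigma_jv\bmod\Pi\}$$
has determinant $\Pi$ and contains $E\cdot(s_j,\operatorname{lc}s)$. Take enough primes that $\Pi$ exceeds the squared length of this vector. A shortest nonzero lattice vector is then proportional to it, because their determinant is a multiple of $\Pi$ of modulus less than $\Pi$. So $2r$ Gauss reductions give $s/\operatorname{lc}s$, at cost $\tilde O(rW)$.

Step 3 now yields the values $a(i)/\operatorname{lc}s$. Interpolation gives $a$ up to a scalar, and an exact division gives $g$. ∎

## 7. The curve: proof of Theorem 1

Put $T=d+\tau$. We prove the bound $\tilde O(d^{4+2\varepsilon}T)$, which suffices because $\varepsilon$ is arbitrary.

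### 7.1 Projection

Compute $p$ and $Q=\sum_{i=0}^eq_i(X)Y^i$, with $q_e\neq0$, at cost $\tilde O(d^3T)$. Both have magnitude $(d,O(T))$. If $e=0$, the curve consists of vertical lines and Theorem 2 suffices. Otherwise put
$$D=\operatorname{Res}_Y(Q,\partial_YQ)\ne0,\qquad R=p\,D\,q_e^{\,d}.$$
The polynomial $R$ has magnitude $(O(d^2),O(dT))$. Since $q_e\mid D$, its real roots are exactly the special values. Let $\mu_\alpha$ be the multiplicity of a root $\alpha$ of $R$, and put $F_\alpha=Q(\alpha,Y)\ne0$.

Theorem 3 computes $R^*$ at cost $\tilde O(d^{4+2\varepsilon}T)$. Theorem 2 isolates its roots at cost $\tilde O(d^{3+2\varepsilon}T)$. A nonreal root has imaginary part of modulus at least half its separation, so we can identify the real roots. By Lemma 4,
$$\sum\mu_\alpha K_\alpha=\tilde O(d^3T).\tag{5}$$
If there are no special values, we count the real roots of $Q(0,Y)$ and stop.

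### 7.2 Exact information about the fibres

*Membership tests.* Given a divisor $A$ of $R^*$, we can decide which special values are roots of $A$ at cost $\tilde O(d^{3+2\varepsilon}T)$. Isolate the roots of $A$. Refine the real ones in rounds $L=1,2,4,\dots$, dropping a root once its interval meets only one isolating interval of $R^*$. This happens once $L\ge K_\alpha+2$. By (5), round $L$ involves $\tilde O(d^3T/L)$ roots, and Theorem 2(b) gives the claimed cost.

We can afford $O(d)$ such tests. Taking $A=p^*$ detects the vertical lines.

Next we find $\deg F_\alpha$ and the number of distinct complex roots of $F_\alpha$. For a divisor $A_0$ of $R^*$ and a sequence $h_0,h_1,\dots$, define $A_{k+1}=\gcd(A_k,h_k)$. For each real root $\alpha$ of $A_0$, membership tests then give the first $k$ with $h_k(\alpha)\ne0$.

*The case $q_e(\alpha)\ne0$.* Take $A_0=R^*/q_e^*$, and let $h_k$ be the $k$-th principal subresultant coefficient of $Q$ and $\partial_YQ$. The first nonvanishing index is $\deg\gcd(F_\alpha,F_\alpha')$.

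At each root of $A_k$, the Sylvester matrix has corank at least $k$. Hence $A_k^k\mid D$. By multiplicativity of the Mahler measure, $A_k$ has magnitude $(O(d^2/k),O(dT/k))$ for $1\le k\le d$. Theorem 3 therefore computes $A_{k+1}$ at cost $\tilde O(d^{4+2\varepsilon}T/(k+1))$. The sum over $k$ is $\tilde O(d^{4+2\varepsilon}T)$.

*The case $q_e(\alpha)=0$.* Take $A_0=q_e^*$. The sequence $h_k=q_{e-k}$ gives $\deg F_\alpha$.

Find $c\in\{0,\dots,d^2\}$ such that $Q(X,c)$ is coprime to $q_e$. Such a $c$ exists because each root of $q_e$ excludes at most $d$ values. Trying all values costs $\tilde O(d^4T)$. Put
$$\hat Q=Y^eQ(X,c+1/Y).$$
Its coefficients have $\tilde O(T)$ bits, and its leading coefficient $Q(X,c)$ does not vanish at $\alpha$. The distinct roots of $\hat Q(\alpha,Y)$ are $0$ and the numbers $1/(\beta-c)$ with $F_\alpha(\beta)=0$. So the principal subresultant coefficients of $\hat Q$ and $\partial_Y\hat Q$ give the number of distinct roots of $F_\alpha$.

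In both sequences, every $A_k$ has magnitude $(d,O(T))$. Each of the $O(d)$ gcds costs $\tilde O(d^{3+2\varepsilon}T)$ by Theorem 3.

### 7.3 Isolating the special fibres

We use the generalized discriminant of [5]. Let $F\in\mathbb C[Y]$ have degree $\ell$, with $1\le\ell\le d$, and use the notation of (F4). Let $\mathcal R(F)$ be the lowest nonzero coefficient, with respect to a new variable $U$, of
$$\operatorname{Res}_Y\Big(F,\ \sum_{k=1}^\ell U^{k-1}F^{(k)}/k!\Big).$$
For constant $F$, put $\mathcal R(F)=1$. For $\ell\ge1$, the product formula for the resultant gives
$$|\mathcal R(F)|=|c|^{2\ell-1}\prod_{i\ne j}|\beta_i-\beta_j|^{m_im_j}.$$
Using $\log^+|\beta_i-\beta_j|\le1+\log^+|\beta_i|+\log^+|\beta_j|$ and $|c|\le\operatorname{Mea}F\le\|F\|$, we get
$$\Gamma(F)\le\ell^2+2\ell\log^+\|F\|-\log|\mathcal R(F)|.$$
Hence, also for constant $F$,
$$H(F)\le2d^2+4d\log^+\|F\|-\log|c^d\mathcal R(F)|.\tag{6}$$

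For $F=F_\alpha$, we have $c^d\mathcal R(F)=G_\alpha(\alpha)$. Here $G_\alpha$ is $q_\ell^{\,d}$ times the appropriate coefficient of the same resultant formed for $\sum_{i\le\ell}q_iY^i$. This integer polynomial has magnitude $(O(d^2),O(dT))$ and is the same for conjugate roots.

Let $L_\alpha$ be an integer within a constant factor of
$$H(F_\alpha)+K_\alpha+dT+d^2\log^+|\alpha|.$$
Since $\log^+\|F_\alpha\|=O(T+d\log^+|\alpha|)$, Lemma 4 together with (5) and (6) gives
$$\sum\mu_\alpha L_\alpha=\tilde O(d^3T).\tag{7}$$

Apply (F4) to $F_\alpha$ for every special value $\alpha$, using the data of §7.2. By (7), this costs $\tilde O(d^4T)$, apart from supplying the coefficients, which is treated in §7.5.

The output identifies the real roots and determines each $|\beta_i-\beta_j|$ within a factor $1\pm1/32$. To estimate such a distance, we read only
$$O\big(1+\log^+|\beta_i|+\log^+|\beta_j|+\log^+(1/|\beta_i-\beta_j|)\big)$$
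bits, doubling the number read until it suffices. These lengths sum to $O(H(F_\alpha))$. So we can also estimate all separations and compute $L_\alpha$ within the same bound.

### 7.4 Connecting the branches

We use horizontal separators, as in Arnon, Collins and McCallum [1]. Fix a special value $\alpha$, and let $\beta_1<\dots<\beta_t$ be the real roots of $F_\alpha$. Put $\sigma_j=\operatorname{sep}(\beta_j)$, measured among all complex roots. Choose dyadic numbers of $O(L_\alpha)$ bits with
$$y_0\in[\beta_1-\sigma_1/2,\ \beta_1-\sigma_1/8],\qquad y_j\in[\beta_j+\sigma_j/8,\ \beta_j+\sigma_j/2]\quad(1\le j\le t).$$
If $t=0$, take $y_0=0$.

For $j\ge1$, every root $\beta\ne\beta_j$ satisfies $|y_j-\beta|\ge|\beta_j-\beta|/2$. The same holds for $y_0$ with $\beta_1$. If $t=0$, we use $|\beta|\ge|\beta-\bar\beta|/2$ instead. Factoring $F_\alpha$ gives, in all cases,
$$|Q(\alpha,y_j)|\ge2^{-O(L_\alpha)}.$$

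Also $d\log^+|y_j|=O(L_\alpha)$, so $|\partial_XQ(x,y_j)|\le2^{O(L_\alpha)}$ for $|x-\alpha|\le1$. Take $\eta=2^{-CL_\alpha}$ for a sufficiently large constant $C$. Then $\eta\le\operatorname{sep}(\alpha)/2$, and
$$Q(x,y_j)\ne0\qquad\text{for }|x-\alpha|\le\eta,\ \ 0\le j\le t.\tag{8}$$

Choose dyadic points $x^\pm$ of $O(L_\alpha)$ bits with $\eta/2\le\pm(x^\pm-\alpha)\le\eta$. Every branch over $(\alpha,x^+]$ is semialgebraic, so it has a limit in $[-\infty,+\infty]$ at $\alpha$. A finite limit is a real root of $F_\alpha$. By (8), the branch meets no line $Y=y_j$. Its value at $x^+$ therefore determines its limit:

- below $y_0$, the limit is $-\infty$;
- between $y_{j-1}$ and $y_j$, the limit is $\beta_j$;
- above $y_t$, the limit is $+\infty$.

The same holds at $x^-$. It remains to locate the $y_j$ among the real roots of $F_\alpha^\pm=Q(x^\pm,Y)$.

These polynomials are square-free of degree $e$. For them, the quantity $c^d\mathcal R$ in (6) equals $R(x^\pm)/p(x^\pm)$. Every root $\alpha'\ne\alpha$ of $R$ satisfies $|x^\pm-\alpha'|\ge|\alpha-\alpha'|/2$, so
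$$|R(x^\pm)|\ge2^{-\deg R}\,\eta^{\mu_\alpha}\,\big|R^{(\mu_\alpha)}(\alpha)/\mu_\alpha!\big|.$$
By (6),
$$H(F_\alpha^\pm)=O\big(\mu_\alpha L_\alpha+\log^+|\mu_\alpha!/R^{(\mu_\alpha)}(\alpha)|\big).$$
Now use (7), and Lemma 4 with the integer polynomials $R^{(\mu_\alpha)}/\mu_\alpha!$. This gives
$$\sum_\alpha H(F_\alpha^\pm)=\tilde O(d^3T).\tag{9}$$
So (F4) isolates the roots of all the $F_\alpha^\pm$ at cost $\tilde O(d^4T)$.

Each $y_j$ lies in at most one of the resulting disjoint real intervals. The number of real roots above $y_j$ is therefore one of two known consecutive integers. Its parity is given by the sign of $q_e(x^\pm)Q(x^\pm,y_j)$. By (8), the last factor has the sign of $F_\alpha(y_j)$, which we know from the leading coefficient and root multiplicities of $F_\alpha$. This determines all branch counts and adjacencies, including vertical asymptotes.

### 7.5 Supplying the coefficients

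Round every precision request up to a power of two. Each fibre then makes only logarithmically many distinct requests.

The computation at $\alpha$ needs $\alpha$ itself to $\tilde O(L_\alpha)$ bits. Run all fibres side by side, in rounds $L=1,2,4,\dots$. In round $L$, refine to $L$ bits those $\alpha$ whose computations are unfinished, and continue each computation until it needs more. By (7), round $L$ involves $\tilde O(d^3T/L)$ roots. By Theorem 2(b), all refinements together cost $\tilde O(d^{3+2\varepsilon}T)$.

A request for the coefficients of $F_\alpha$ or $F_\alpha^\pm$ requires evaluating at most $d+1$ polynomials of magnitude $(d,O(T))$ at one point. The precision is $\tilde O(N_\alpha)$, where
$$N_\alpha=L_\alpha+H(F_\alpha^+)+H(F_\alpha^-).$$
Since $dT=O(N_\alpha)$, Lemma 5 serves the request at cost $\tilde O(d^{1+\varepsilon}N_\alpha)$. By (7) and (9), the total is $\tilde O(d^{4+\varepsilon}T)$.

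Every step is within $\tilde O(d^{4+2\varepsilon}T)$, and together they give the full cylindrical description. This proves Theorem 1. ∎

## References

1. D. Arnon, G. Collins, S. McCallum. Cylindrical algebraic decomposition II: an adjacency algorithm for the plane. *SIAM J. Comput.* 13 (1984).
2. R. Becker, M. Sagraloff, V. Sharma, C. Yap. A near-optimal subdivision algorithm for complex root isolation based on the Pellet test and Newton iteration. arXiv:1509.06231.
3. J. Böhm, W. Decker, C. Fieker, G. Pfister. The use of bad primes in rational reconstruction. *Math. Comp.* 84 (2015).
4. Y. Bouzidi, S. Lazard, G. Moroz, M. Pouget, F. Rouillier, M. Sagraloff. Solving bivariate systems using rational univariate representations. *J. Complexity* 37 (2016).
5. D. N. Diatta, S. Diatta, F. Rouillier, M.-F. Roy, M. Sagraloff. Bounds for polynomials on algebraic numbers and application to curve topology. arXiv:1807.10622.
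6. Y. Feng, I. Nir. Finding integer roots of polynomials in nearly optimal time. arXiv:2611.04730.
7. J. von zur Gathen, J. Gerhard. *Modern Computer Algebra*, 3rd ed. Cambridge University Press, 2013.
8. D. Harvey, M. Hittmeir. A deterministic algorithm for finding $r$-power divisors. arXiv:2202.12401.
9. N. Higham. *Accuracy and Stability of Numerical Algorithms*, 2nd ed. SIAM, 2002.
10. K. Kedlaya, C. Umans. Fast polynomial factorization and modular composition. *SIAM J. Comput.* 40 (2011).
11. P. Kirchner, T. Espitau, P.-A. Fouque. Towards faster polynomial-time lattice reduction. *CRYPTO* 2021.
12. P. Kirrinnis. Partial fraction decomposition in $\mathbb C(z)$ and simultaneous Newton iteration for factorization in $\mathbb C[z]$. *J. Complexity* 14 (1998).
13. A. Kobel, M. Sagraloff. On the complexity of computing with planar algebraic curves. *J. Complexity* 31 (2015).
14. K. Mehlhorn, M. Sagraloff, P. Wang. From approximate factorization to root isolation with application to cylindrical algebraic decomposition. *J. Symbolic Comput.* 66 (2015). arXiv:1301.4870.
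15. G. Moroz. New data structure for univariate polynomial approximation and applications to root isolation, numerical multipoint evaluation, and other problems. arXiv:2106.02505.
16. A. Neumaier, D. Stehlé. Faster LLL-type reduction of lattice bases. *ISSAC* 2016.
17. I. Nir. Faster deterministic integer root finding for integer polynomials. arXiv:2608.00668.
18. V. Pan. Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding. *J. Symbolic Comput.* 33 (2002).
19. A. Schönhage. *The fundamental theorem of algebra in terms of computational complexity.* Technical report, Tübingen, 1982.
20. A. Schönhage. Fast reduction and composition of binary quadratic forms. *ISSAC* 1991.
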